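\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\e}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\sn}{sn}

\begin{document}

\title[The relative isoperimetric inequality]{The relative isoperimetric inequality\\ in Cartan-Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
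We show that a region outside a convex set in a Cartan-Hadamard manifold has at least as much free boundary as a half-ball of the same volume in the model space. This settles the relative form of the Cartan-Hadamard conjecture in all dimensions $n\geq4$, for every nonpositive curvature bound. The proof rests on a sharp Sobolev inequality for free boundary submanifolds of any codimension.
\end{abstract}

\subjclass[2020]{Primary: 53C20, 49Q20; Secondary: 53C42, 46E35.}
\keywords{Relative Perimeter, Convex Set, Free Boundary, Reshetnyak Gluing, Sobolev Inequality, Isoperimetric Profile.}

\maketitle
\tableofcontents

\section{Introduction}

Let $M^n$ be a \emph{Cartan-Hadamard manifold}, i.e., a complete simply connected Riemannian manifold whose sectional curvatures satisfy $K\leq\kappa$ for a constant $\kappa\leq0$. By the \emph{model space} we mean the space of this kind with $K\equiv\kappa$. Let $C\subset M$ be a nonempty closed convex set. The \emph{relative perimeter} $\per_C(\Omega)$ of a measurable set $\Omega\subset M\setminus C$ is its perimeter in the open set $M\setminus C$. Thus the part of $\partial\Omega$ which rests on $C$ is not counted. When $M$ is the model space and $C$ is a half-space, the least relative perimeter for a given volume $v$ is attained by a half-ball centered on $\partial C$. Let $\I(v)$ denote this least value. The natural comparison inequality is then
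\begin{equation}\label{eq:RII}
\per_C(\Omega)\geq \I\big(\vol(\Omega)\big).
\end{equation}
For $\kappa=0$ it reads $\per_C(\Omega)^n\geq \frac12 n^n\vol(\mathbf{B}^n)\vol(\Omega)^{n-1}$, where $\mathbf{B}^n$ is the unit ball in $\R^n$.

\begin{problem}\label{prob}
Does the relative isoperimetric inequality \eqref{eq:RII} hold outside every closed convex set in a Cartan-Hadamard manifold?
\end{problem}

This question goes back to Choe \cite{choe2003}, who answered it for surfaces with $\kappa=0$. Choe \cite{choe2006} then treated the case $n=4$, $\kappa=0$, by doubling along $C$ and adapting Croke's integral geometry. Choe and Ritor\'e \cite{choe-ritore} settled the case $n=3$ for all $\kappa\leq0$. For $M=\R^n$ the inequality is due to Choe, Ghomi, and Ritor\'e \cite{cgr}, who derived it from an estimate for total positive curvature; see also Fusco and Morini \cite{fusco-morini} for the case of equality. As far as we know, Problem \ref{prob} has not been answered in the literature for $n\geq5$, or for $n=4$ with $\kappa<0$. Here we solve it in all these cases.

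\begin{theorem}\label{thm:main}
Let $M^n$, $n\geq4$, be a Cartan-Hadamard manifold with $K\leq\kappa\leq0$, and $C\subset M$ be a nonempty closed convex set. Then \eqref{eq:RII} holds for every bounded measurable set $\Omega\subset M\setminus C$. If $C$ has smooth boundary and equality holds with $\vol(\Omega)>0$, then, up to a null set, $\Omega$ is a geodesic half-ball centered at a point of $\partial C$, and is isometric to a half-ball in the model space.
\end{theorem}

Problem \ref{prob} is the relative form of the \emph{generalized Cartan-Hadamard conjecture}, which compares the full perimeter of $\Omega$ with that of a ball in the model space. For $\kappa=0$ that conjecture was proved in dimensions $2$, $3$, and $4$ by Weil \cite{weil}, Kleiner \cite{kleiner}, and Croke \cite{croke} respectively. Ghomi and Spruck \cite{ghomi-spruck} reduced it in every dimension to an inequality for the total curvature of convex hypersurfaces. Very recently Chen, Ghomi, and Wang \cite{cgw} established it for $n\leq 9$, and OpenAI \cite{openai1} established it for all $n$ and all $\kappa\leq 0$; see also Agnoletto, Da Silva, Nardulli, and Resende \cite{adnr}.

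These results do not contain \eqref{eq:RII}, since the double of $M\setminus C$ is in general not a Cartan-Hadamard manifold. When $\kappa=0$ there is a shortcut to the inequality, though not to its equality case, through the filling theorem of \cite{openai2}. We point this out in Note \ref{note:filling}. The proof given here covers all $\kappa\leq0$ and uses none of these recent theorems.

We combine two earlier ideas. The first is Choe's doubling \cite{choe2006}. The second, which is due to \cite{openai1} (see also \cite{adnr}), is to obtain the isoperimetric inequality from a sharp Sobolev inequality of Michael-Simon type on the boundary of a minimizer. Our version of that inequality is Theorem \ref{thm:sobolev}, which holds for submanifolds of any codimension meeting $C$ orthogonally. For submanifolds which avoid $C$ we claim no novelty for this inequality or for the method. The new point is that the argument may be carried out across the singular locus of the doubled space, where minimizers for the Sobolev quotient need not be symmetric and the distance function is not smooth.

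In Section \ref{sec:double} we glue two copies of $M$ along $C$ and record the properties of the resulting distance function. In Section \ref{sec:comparison} we show that this function generates supersolutions of a Yamabe type operator on the double of a free boundary submanifold, and derive an integral comparison formula. The formula is applied twice in Section \ref{sec:sobolev} to prove the Sobolev inequality. Theorem \ref{thm:main} is proved in Section \ref{sec:RII}.

We should mention two limitations. We characterize equality only when $\partial C$ is smooth. Furthermore, the method needs orthogonal contact, so it does not yield the corresponding capillary inequalities for other contact angles.

\section{The Doubled Space and Its Distance Function}\label{sec:double}

Set $\sn(r):=\sinh(\sqrt{-\kappa}\,r)/\sqrt{-\kappa}$ if $\kappa<0$, and $\sn(r):=r$ if $\kappa=0$. The function
$$
\Psi(r):=4\sn^2(r/2)
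$$
will play the role of $r^2$. It satisfies
\begin{equation}\label{eq:Psi}
\Psi''=2-\kappa\Psi,\qquad (\Psi')^2=4\Psi-\kappa\Psi^2=4\sn^2.
\end{equation}
In Sections \ref{sec:double} to \ref{sec:sobolev} we assume that $C$ has \emph{smooth boundary}, i.e., it is a smooth $n$-dimensional submanifold with boundary. Let $N$ be the outward unit normal of $C$, and $d_C$ be the distance from $C$. Then $d_C$ is smooth on $M\setminus C$ up to the boundary, and $\nabla d_C=N$ on $\partial C$.

Let $\wh M$ be the space obtained by gluing two copies $M_+$, $M_-$ of $M$ along $C$. The distance $\wh d$ of $\wh M$ agrees with the distance $d$ of $M$ on each copy, while
\begin{equation}\label{eq:across}
\wh d(x,y)=\min_{c\in C}\big(d(x,c)+d(c,y)\big),\qquad x\in M_+,\; y\in M_-.
\end{equation}
Exchanging the copies is an isometric involution of $\wh M$ with fixed set $C$. We put
$$
\rho(x,y)=\rho_y(x):=\Psi\big(\wh d(x,y)\big).
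$$
By Reshetnyak's gluing theorem \cite[Thm. II.11.1]{bridson-haefliger}, $\wh M$ is a proper CAT$(\kappa)$ space. Comparison with the model plane then yields:

\begin{lemma}[\cite{bridson-haefliger}]\label{lem:convex}
For every $y\in\wh M$ and every unit speed geodesic $\gamma$ in $\wh M$, the function $f:=\rho_y\circ\gamma$ satisfies $f''\geq2-\kappa f$ in the sense of distributions. In particular $f$ is convex.
\end{lemma}

Fix $y\in\wh M$, and let $\rho_\pm\colon M\to\R$ be the restrictions of $\rho_y$ to $M_\pm$. These functions are locally Lipschitz and agree on $C$. Part (ii) of the next observation will take the place of a Neumann condition.

\begin{lemma}\label{lem:reflect}
The functions $\rho_\pm$ are locally $\C^{1,1}$ on $M\setminus C$, where they satisfy
\begin{enumerate}[(i)]
\item $|\nabla\rho_\pm|^2\leq4\rho_\pm-\kappa\rho_\pm^2$,
\item $\langle\nabla\rho_++\nabla\rho_-,\nabla d_C\rangle\geq0$.
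\end{enumerate}
\end{lemma}
\begin{proof}
Say $y\in M_+$. Then $\rho_+$ is smooth. By \eqref{eq:across}, $\rho_-$ is the minimum of the functions $x\mapsto\Psi(d(x,c)+d(c,y))$, $c\in C$. Near a given point of $M\setminus C$ we may restrict $c$ to a compact set, and then these functions have uniformly bounded second derivatives. So $\rho_-$ is locally semiconcave on $M\setminus C$. It is also convex, by Lemma \ref{lem:convex}. Hence it is locally $\C^{1,1}$ \cite[Cor. 3.3.8]{cannarsa-sinestrari}. Since $\wh d(\cdot,y)$ is $1$-Lipschitz, (i) follows from \eqref{eq:Psi}.

To see (ii), write $x\in M\setminus C$ as $\exp_p(s_0N)$, where $p\in\partial C$ and $s_0=d_C(x)$. Let $\gamma(s)$ be the point $\exp_p(|s|N)$, taken in $M_+$ for $s\geq0$ and in $M_-$ for $s\leq0$. Since $d_C(\gamma(s))=|s|$, \eqref{eq:across} shows that $\gamma$ is a geodesic of $\wh M$. So $f:=\rho_y\circ\gamma$ is convex, and $f'(s_0)-f'(-s_0)\geq0$. This is (ii) at $x$.
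\end{proof}

We also need the following form of the variance inequality, which is well known for $\kappa=0$ \cite{sturm}.

\begin{lemma}\label{lem:barycenter}
Let $\nu$ be a probability measure with bounded support in $\wh M$. Then $F(y):=\int\rho_y\,d\nu$ has a unique minimum point $b$. Furthermore, if $\ol\rho:=F(b)$, then
$$
\iint\rho\,d\nu\,d\nu\geq2\ol\rho\,\Big(1-\frac{\kappa\ol\rho}4\Big).
$$
\end{lemma}
\begin{proof}
Since $F$ is continuous and proper, it has a minimum point $b$. Along a unit speed geodesic issuing from $b$ we have $F(0)=\ol\rho$, $F'(0^+)\geq0$, and $F''\geq2-\kappa F$ by Lemma \ref{lem:convex}. By \eqref{eq:Psi}, the function $\ol\rho+(1-\kappa\ol\rho/2)\Psi$ satisfies these three conditions with equality. As $\kappa\leq0$, it follows that
$$
F(y)\geq\ol\rho+\Big(1-\frac{\kappa\ol\rho}2\Big)\rho(b,y)
$$
for all $y$. So $b$ is unique. Integrating with respect to $\nu$ completes the proof.
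\end{proof}

We call $b$ the \emph{barycenter} of $\nu$.

\section{The Comparison Formula}\label{sec:comparison}

A \emph{free boundary submanifold} is a smooth manifold $\Gamma^m$, with possibly empty boundary, which is smoothly immersed in $M$ so that its interior lies in $M\setminus C$, its boundary lies in $\partial C$, and its inward conormal is $N$. We do not assume that $\Gamma$ is connected, compact, or complete. Let $\HH$ be the normalized mean curvature vector of $\Gamma$, i.e., $1/m$ times the trace of its second fundamental form, and $d\sigma$ be its volume element. Throughout, $m\geq3$ and
$$
c_m:=\frac4{m(m-2)},\qquad p:=\frac{2m}{m-2},\qquad s_m:=\vol(\Sp^m).
$$

Let $\wh\Gamma$ be the \emph{double} of $\Gamma$, which consists of two copies $\Gamma_\pm$ glued along $\partial\Gamma$. Using geodesic collars, $\wh\Gamma$ becomes a smooth manifold without boundary. Its Riemannian metric is continuous, and is smooth away from the \emph{seam} $\partial\Gamma$. We map $\Gamma_\pm$ into $M_\pm$, and so regard $\rho_y$ as a locally Lipschitz function on $\wh\Gamma$. Gradients on $\wh\Gamma$ are denoted by $\nabla^\top$. We set
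$$
\E(f,\psi):=\int_{\wh\Gamma}\Big(c_m\langle\nabla^\top f,\nabla^\top\psi\rangle+(|\HH|^2+\kappa)f\psi\Big)d\sigma,\qquad\E(f):=\E(f,f).
$$
Given $y\in\wh M$ and $a>0$, we write
\begin{equation}\label{eq:zgq}
z:=\rho_y+a,\qquad g:=z^{-(m-2)/2},\qquad q:=4a+\kappa a^2.
\end{equation}

\begin{proposition}\label{prop:super}
For every Lipschitz function $\psi\geq0$ with compact support on $\wh\Gamma$,
$$
\E(g,\psi)\geq q\int_{\wh\Gamma}z^{-2}g\,\psi\,d\sigma.
$$
\end{proposition}
\begin{proof}
First we work in the interior of one copy $\Gamma_\pm$, and write $\rho=\rho_\pm$. By Lemma \ref{lem:reflect}, the restriction of $\rho$ to $\Gamma$ is locally $\C^{1,1}$. Let $x$ be a point where this restriction is twice differentiable, and $e\in T_x\Gamma$ be a unit vector. Let $\alpha$ and $\gamma$ be the geodesics of $\Gamma$ and $M$ with initial velocity $e$, and $\mathrm{II}$ be the second fundamental form of $\Gamma$. In normal coordinates, $\alpha(s)=\gamma(s)+\frac{s^2}2\mathrm{II}(e,e)+O(s^3)$. Since $\rho$ is $\C^1$ in $M\setminus C$,
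$$
\rho(\alpha(s))+\rho(\alpha(-s))=\rho(\gamma(s))+\rho(\gamma(-s))+s^2\langle\nabla\rho,\mathrm{II}(e,e)\rangle+o(s^2).
$$
Applying Lemma \ref{lem:convex} to $\gamma$, and summing over an orthonormal basis, we obtain
$$
\Delta_\Gamma\rho\geq m(2-\kappa\rho)+m\langle\HH,\nabla^\perp\rho\rangle
$$
almost everywhere on $\Gamma$, where $\nabla^\perp\rho$ is the normal component of $\nabla\rho$. A direct computation gives
$$
-c_m\Delta_\Gamma g+(|\HH|^2+\kappa)g=z^{-2}g\,Q,\qquad Q:=\frac2m z\Delta_\Gamma z-|\nabla^\top z|^2+(|\HH|^2+\kappa)z^2.
$$
By Lemma \ref{lem:reflect}(i), $|\nabla^\top z|^2\leq4\rho-\kappa\rho^2-|\nabla^\perp\rho|^2$. Thus
\begin{align*}
Q&\geq2z(2-\kappa\rho)-4\rho+\kappa\rho^2+\kappa z^2+|\nabla^\perp\rho+z\HH|^2\\
&=4a+\kappa a^2+|\nabla^\perp\rho+z\HH|^2\;\geq\;q.
\end{align*}
So the desired inequality holds whenever $\psi$ vanishes near the seam.

For general $\psi$, let $\chi:=\min\{(d_C/\e-1)_+,1\}$. Then the inequality holds for $\chi\psi$. By dominated convergence, as $\e\to0$ every term converges to the corresponding term for $\psi$, except for the one in $\E(g,\chi\psi)$ which involves $\nabla^\top\chi$. This term equals
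$$
T_\e:=-\frac2{m\e}\int_{\Gamma\cap\{\e<d_C<2\e\}}\sum_\pm\psi_\pm z_\pm^{-m/2}\big\langle\nabla^\top\rho_\pm,\nabla^\top d_C\big\rangle\,d\sigma,
$$
where the subscripts indicate restriction to $\Gamma_\pm$. It remains to show that $\limsup T_\e\leq0$.

Since $\psi$ has compact support and $\Gamma$ is transversal to $\partial C$, the integrand is supported in a set of volume $O(\e)$, which lies within distance $O(\e)$ of $\partial\Gamma$. On this set
$$
\psi_+z_+^{-m/2}-\psi_-z_-^{-m/2}=O(\e),\qquad\nabla^\top d_C=\nabla d_C+O(\e).
$$
The first estimate holds because $\psi$ and $z$ are Lipschitz across the seam, and the second because $\Gamma$ meets $\partial C$ orthogonally. So Lemma \ref{lem:reflect}(ii) shows that the integrand is bounded below by $-O(\e)$. Hence $T_\e\leq O(\e)$, which completes the proof.
\end{proof}

We say that an open set $U\subset\wh\Gamma$ is \emph{admissible} if it has finite volume, its image in $\wh M$ is bounded, and $|\HH|$ is bounded on $U$. Let $H^1_0(U)$ be the closure in $H^1(U)$ of the Lipschitz functions with compact support in $U$. On an admissible set, $g$ and $1/g$ are bounded and have bounded gradients. So Proposition \ref{prop:super} holds for all $\psi\geq0$ in $H^1_0(U)$.

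A bounded nonzero function $u\geq0$ in $H^1_0(U)$ will be called \emph{extremal} if, with $V:=\int u^p\,d\sigma$,
\begin{equation}\label{eq:extremal}
\E(u,f)=\int u^{p-1}f\,d\sigma\qquad\text{and}\qquad\E(f)\geq V^{2/m}\|f\|_{L^p}^2
\end{equation}
for all $f\in H^1_0(U)$. We do not assume that $u$ takes the same values on $\Gamma_+$ and $\Gamma_-$. For an extremal function $u$, and $z$, $g$ as in \eqref{eq:zgq}, set
$$
w:=u^{2/(m-2)},\qquad\zeta:=wz,\qquad\xi:=\frac ug=\zeta^{(m-2)/2}.
$$
Note that $\xi$ is a bounded function in $H^1_0(U)$. We define a probability measure $\mu$ and a finite measure $\lambda$ on $U$ by
$$
d\mu:=\frac{u^p}V\,d\sigma,\qquad d\lambda:=\frac4{(m-2)^2V}\,g^2|\nabla^\top\xi|^2\,d\sigma.
$$
Both are concentrated on the set $\{u>0\}$, where $V\,d\lambda=u^2|\nabla^\top\log\zeta|^2d\sigma$.

\begin{theorem}[Comparison Formula]\label{thm:comparison}
Let $u$ be an extremal function on an admissible set $U$. Then for every $\C^1$ function $\phi\geq0$ on $[0,\infty)$,
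$$
\int\Big(\frac{m-2}m\,\phi(\zeta)+\frac2m\,\zeta\phi'(\zeta)\Big)d\lambda\leq\int\phi(\zeta)\Big(1-\frac q{\zeta^2}\Big)d\mu.
$$
\end{theorem}
\begin{proof}
Let $\theta(\xi):=\xi\,\phi(\xi^{2/(m-2)})$. This function is $\C^1$ on $[0,\infty)$, vanishes at $0$, and has derivative $\theta'(\xi)=\phi(\zeta)+\frac2{m-2}\zeta\phi'(\zeta)$. So $g\theta(\xi)$ and $u\theta(\xi)$ are nonnegative functions in $H^1_0(U)$. Since $g\nabla^\top u-u\nabla^\top g=g^2\nabla^\top\xi$, we have
$$
\E\big(u,g\theta(\xi)\big)-\E\big(g,u\theta(\xi)\big)=c_m\int\theta'(\xi)\,g^2|\nabla^\top\xi|^2d\sigma=\frac{m-2}m\,V\int\theta'(\xi)\,d\lambda.
$$
By \eqref{eq:extremal}, the first term on the left is $V\int\phi(\zeta)\,d\mu$. By Proposition \ref{prop:super}, the second is at least $q\int z^{-2}u^2\phi(\zeta)\,d\sigma=qV\int\zeta^{-2}\phi(\zeta)\,d\mu$. This gives the formula.
\end{proof}

\section{The Sobolev Inequality}\label{sec:sobolev}

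In this section we estimate the volume $V$ of an extremal function $u$ by means of the scale invariant quantity
$$
\mathcal{D}:=\iint w(x)\,w(y)\,\rho(x,y)\,d\mu(x)\,d\mu(y).
$$
A lower bound for $\mathcal{D}$ comes from centering the comparison formula at a barycenter. An upper bound comes from centering it at points of $\wh\Gamma$.

Let $\ol w:=\int w\,d\mu$, and $\nu$ be the probability measure $w\mu/\ol w$, pushed forward to $\wh M$. Let $b$ and $\ol\rho$ be as in Lemma \ref{lem:barycenter}. Note that $\ol\rho>0$, since $\nu$ is not a point mass.

\begin{lemma}\label{lem:lower}
We have $\mathcal{D}\geq2$. If equality holds, then $\ol w^2\ol\rho(1-\kappa\ol\rho/4)=1$, and $w(\rho_b+a)$ is constant $\mu$-almost everywhere for some $a>0$.
\end{lemma}
\begin{proof}
In \eqref{eq:zgq} take $y:=b$ and $a:=\ol\rho/(1-\kappa\ol\rho/2)$. A short computation shows that
$$
q>0\qquad\text{and}\qquad\frac{(\ol\rho+a)^2}q=\ol\rho\Big(1-\frac{\kappa\ol\rho}4\Big).
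$$
Theorem \ref{thm:comparison} with $\phi(\zeta)=\zeta$ yields $\int\zeta\,d\mu\geq q\int\zeta^{-1}d\mu$. Furthermore $\int\zeta\,d\mu=\ol w(\ol\rho+a)$. So, by Lemma \ref{lem:barycenter} and the Cauchy-Schwarz inequality,
$$
\mathcal{D}\geq2\ol w^2\ol\rho\Big(1-\frac{\kappa\ol\rho}4\Big)=\frac2q\Big(\int\zeta\,d\mu\Big)^2\geq2\int\zeta\,d\mu\int\zeta^{-1}d\mu\geq2.
$$
If $\mathcal{D}=2$, then equality holds at each step, and the last step forces $\zeta$ to be constant.
\end{proof}

\begin{lemma}\label{lem:ode}
For every $y\in\wh M$ and $t\geq0$,
$$
\int(1+t\,w\rho_y)^{-m}d\mu\leq\Big(1+2t\int w\rho_y\,d\mu\Big)^{-m/2}.
$$
\end{lemma}
\begin{proof}
It is enough to prove this with $\zeta=w(\rho_y+a)$ in place of $w\rho_y$, for $a$ so small that $q\geq0$, and then let $a\to0$. Set
$$
F:=(1+t\zeta)^{-(m-2)/2},\qquad e(t):=\frac{\E(uF)}V,\qquad P(t):=\int(1+t\zeta)^{-m}d\mu.
$$
The functions $uF$ and $uF^2$ lie in $H^1_0(U)$, since they have the form $g\theta(\xi)$ as in the proof of Theorem \ref{thm:comparison}. As $\int(uF)^pd\sigma=VP$, the inequality in \eqref{eq:extremal} gives
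\begin{equation}\label{eq:Pe}
P\leq e^{m/(m-2)}.
\end{equation}
Next, $\E(uF)=\E(u,uF^2)+c_m\int_{\{u>0\}} u^2|\nabla^\top F|^2d\sigma$. So the equation in \eqref{eq:extremal} gives
$$
e(t)=\int(1+t\zeta)^{2-m}d\mu+\frac{m-2}m\,t^2\int\zeta^2(1+t\zeta)^{-m}d\lambda.
$$
Since $\zeta$ is bounded, we may differentiate under the integral signs. With $\phi(\zeta):=\zeta^2(1+t\zeta)^{-m}$, we find that
$$
e+\frac{2t}{m-2}\,e'=P-t^2\int\phi\,d\mu+t^2\int\Big(\frac{m+2}m-\frac{2t\zeta}{1+t\zeta}\Big)\phi\,d\lambda.
$$
The last integrand is exactly $\frac{m-2}m\phi+\frac2m\zeta\phi'$. Thus Theorem \ref{thm:comparison} and \eqref{eq:Pe} yield
$$
e+\frac{2t}{m-2}\,e'\leq P\leq e^{m/(m-2)}.
$$
In terms of $k:=e^{-2/(m-2)}$ this reads $k-tk'\leq1$. So $(k(t)-1)/t$ is nondecreasing. Since $k(0)=1$ and $k'(0)=2\int\zeta\,d\mu$, it follows that $k(t)\geq1+2t\int\zeta\,d\mu$. Finally $P\leq k^{-m/2}$ by \eqref{eq:Pe}, as desired.
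\end{proof}

\begin{proposition}\label{prop:volume}
Every extremal function on an admissible set satisfies $V\geq s_m$. If $V=s_m$, then $\mathcal{D}=2$.
\end{proposition}
\begin{proof}
Away from the seam, $u$ is a bounded solution of an elliptic equation, and so it is continuous. Let $y\in U$ be a point off the seam with $u(y)>0$. Such points have full $\mu$-measure. In normal coordinates of $\Gamma$ centered at $y$ we have $\rho_y(x)=(1+o(1))|x|^2$. Recall that $\int_{\R^m}(1+|x|^2)^{-m}dx=2^{-m}s_m$, and $V\,d\mu=w^md\sigma$. Rescaling the coordinates by $\sqrt{t\,w(y)}$, and using Fatou's lemma, we obtain
$$
\liminf_{t\to\infty}\;t^{m/2}\,V\int(1+t\,w\rho_y)^{-m}d\mu\geq2^{-m}s_m\,w(y)^{m/2}.
$$
Together with Lemma \ref{lem:ode}, this yields
$$
w(y)\int w\rho_y\,d\mu\leq2\Big(\frac V{s_m}\Big)^{2/m}.
$$
Integrating with respect to $d\mu(y)$ gives $\mathcal{D}\leq2(V/s_m)^{2/m}$. Now Lemma \ref{lem:lower} completes the proof.
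\end{proof}

We are ready to prove the main result of this section.

\begin{theorem}\label{thm:sobolev}
Let $M$ be a Cartan-Hadamard manifold with $K\leq\kappa\leq0$, $C\subset M$ be a closed convex set with smooth boundary, and $\Gamma^m$, $m\geq3$, be a free boundary submanifold of any codimension. Then
\begin{equation}\label{eq:sobolev-double}
\E(f)\geq s_m^{2/m}\|f\|^2_{L^p(\wh\Gamma)}
\end{equation}
for every Lipschitz function $f$ with compact support on $\wh\Gamma$. In particular, for every Lipschitz function $f$ with compact support on $\Gamma$, which need not vanish on $\partial\Gamma$,
\begin{equation}\label{eq:sobolev}
\int_\Gamma\Big(\frac4{m(m-2)}|\nabla^\top f|^2+(|\HH|^2+\kappa)f^2\Big)d\sigma\geq\Big(\frac{s_m}2\Big)^{2/m}\|f\|^2_{L^p(\Gamma)}.
\end{equation}
\end{theorem}
\begin{proof}
Inequality \eqref{eq:sobolev} follows from \eqref{eq:sobolev-double} by even reflection. To prove \eqref{eq:sobolev-double}, let $U\subset\wh\Gamma$ be an open set with compact closure, and let $Y$ be the infimum of $\E(f)$ over all $f\in H^1_0(U)$ with $\|f\|_{L^p}=1$. Suppose, towards a contradiction, that $Y<s_m^{2/m}$. We will produce an extremal function with $V<s_m$, by the standard argument from the Yamabe problem.

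First we check that $\E$ is coercive. Choose any $y$, and choose $a$ so that $q>0$. For Lipschitz $f$ with compact support in $U$, Proposition \ref{prop:super} gives
$$
\E(f)=\E(g,f^2/g)+c_m\int g^2|\nabla^\top(f/g)|^2d\sigma\geq q\int z^{-2}f^2d\sigma.
$$
Since $z$ and $|\HH|$ are bounded on $U$, it follows that $\E$ is equivalent to the square of the $H^1$ norm. In particular $Y>0$.

Next, since the metric of $\wh\Gamma$ is continuous, the sharp Euclidean Sobolev inequality and a partition of unity yield Aubin's inequality \cite{aubin}: for each $\e>0$ there is a constant $A_\e$ such that
$$
(s_m^{2/m}-\e)\|f\|_{L^p}^2\leq c_m\|\nabla^\top f\|_{L^2}^2+A_\e\|f\|_{L^2}^2,\qquad f\in H^1_0(U).
$$
Let $f_j$ be a minimizing sequence for $Y$ which converges to $f$ weakly in $H^1$, strongly in $L^2$, and almost everywhere. Then
$$
Y+o(1)=\E(f)+\E(f_j-f)\geq Y\|f\|_{L^p}^2+(s_m^{2/m}-\e)\|f_j-f\|_{L^p}^2+o(1).
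$$
By the Brezis-Lieb lemma \cite{brezis-lieb}, $\|f\|_{L^p}^p+\|f_j-f\|_{L^p}^p\to1$. Choosing $\e<s_m^{2/m}-Y$, we conclude that $f_j\to f$ in $L^p$. So $f$ is a minimizer.

Now $u:=Y^{(m-2)/4}|f|$ satisfies \eqref{eq:extremal}, with $V=Y^{m/2}$. It is bounded, by the iteration argument of Trudinger and Brezis-Kato \cite{trudinger,brezis-kato}, which requires only bounded measurable coefficients. Thus $u$ is extremal and $V<s_m$. This contradicts Proposition \ref{prop:volume}.
\end{proof}

Setting $f=1$ in \eqref{eq:sobolev} and applying H\"older's inequality, we obtain a bound on total mean curvature of Willmore type. It is sharp for hemispheres in the model space.

\begin{corollary}
Every compact free boundary submanifold $\Gamma^m$, $m\geq3$, satisfies
$$
\int_\Gamma\big(|\HH|^2+\kappa\big)_+^{m/2}\,d\sigma\geq\frac{s_m}2.
$$
\end{corollary}

\section{The Relative Isoperimetric Inequality}\label{sec:RII}

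From now on $m:=n-1\geq3$. For $v>0$, let $R=R(v)$ be the radius of the half-ball of volume $v$ in the model space, and $h=h(v):=\sn'(R)/\sn(R)$ be the mean curvature of its spherical part. Then
\begin{equation}\label{eq:model}
\I(v)=\frac{s_m}2\sn^m(R),\qquad\I'(v)=mh,\qquad h^2+\kappa=\frac1{\sn^2(R)}.
\end{equation}
Minimizers of relative perimeter need not exist in $M$. To avoid introducing a second obstacle, we weight the volume instead. Given a smooth function $\varphi\colon M\to[0,1]$, set
$$
J_\varphi(E):=\per_C(E)-\I\Big(\int_E\varphi\Big)
$$
for bounded measurable sets $E\subset M\setminus C$. Minimizers of $J_\varphi$ have the following properties.

\begin{lemma}\label{lem:regular}
Suppose that $C$ has smooth boundary, $E$ minimizes $J_\varphi$, and $v:=\int_E\varphi>0$. Then the closure of the reduced boundary of $E$ in $M\setminus C$ is the disjoint union of an embedded free boundary hypersurface $\Gamma$ and a compact set $S$ with $\mathcal{H}^{m-2}(S)=0$. Furthermore,
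\begin{enumerate}[(i)]
\item $\vol(\Gamma)=\per_C(E)>0$, and $|\HH|=h(v)\varphi$ on $\Gamma$,
\item $\wh\Gamma$ is admissible, and the constant functions belong to $H^1_0(\wh\Gamma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\I$ is Lipschitz near $v$, there is a constant $\Lambda$ such that
\begin{equation}\label{eq:almost}
\per_C(E)\leq\per_C(E')+\Lambda\vol(E\triangle E')
\end{equation}
whenever $E'\subset M\setminus C$ differs from $E$ only within a sufficiently small ball. The regularity theory for sets satisfying \eqref{eq:almost} states that the closure of the reduced boundary is a $\C^{1,\alpha}$ hypersurface with boundary, which meets $\partial C$ orthogonally, outside a closed set $S$ with $\mathcal{H}^{n-3}(S)=0$. See \cite{maggi,morgan} for interior points, and \cite{gruter,gruter-jost,dephilippis-maggi1,dephilippis-maggi2} for points of $\partial C$.

By \eqref{eq:model}, the first variation of $J_\varphi$ shows that $\Gamma$ has mean curvature $h(v)\varphi$. So $\Gamma$ is smooth up to its boundary by Schauder theory. Every component of $M\setminus C$ is unbounded, because it contains the outward normal rays of $C$. Thus $\per_C(E)>0$, and we have (i). It follows that $\wh\Gamma$ is admissible.

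Taking $E'=E\setminus B_r(x)$ in \eqref{eq:almost} shows that $\vol(\Gamma\cap B_r(x))\leq Ar^m$ for all small $r$, with $A$ independent of $x$. Given $\e>0$, cover $S$ by finitely many balls $B_{r_i}(x_i)$ with $\sum r_i^{m-2}<\e$. Let $f_i$ be $0$ on $B_{r_i}(x_i)$, $1$ outside $B_{2r_i}(x_i)$, and linear in the distance from $x_i$ in between. Then $f:=\min_i f_i$ has compact support in $\Gamma$, and $\int_\Gamma|\nabla^\top f|^2\leq2^mA\e$. Since $f\to1$ in $L^2(\Gamma)$ as $\e\to0$, we obtain (ii).
\end{proof}

\begin{proof}[Proof of the inequality in Theorem \ref{thm:main}]
First suppose that $C$ is compact and has smooth boundary. Assume that \eqref{eq:RII} fails for a bounded set $\Omega$. Choose $\varphi$ with compact support and $\varphi=1$ on $\Omega$. Then $J_\varphi(\Omega)<0$.

Let $B$ be a geodesic ball whose interior contains $C$ and the support of $\varphi$. Since $B$ is convex, replacing a set $E$ by $E\cap B$ does not increase $\per_C(E)$, and it does not change $\int_E\varphi$. So compactness and lower semicontinuity for sets of finite perimeter provide a minimizer $E$ of $J_\varphi$. Since $J_\varphi(E)<0$, we have $v:=\int_E\varphi>0$.

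Let $\Gamma$ be as in Lemma \ref{lem:regular}. Then $|\HH|^2+\kappa\leq h^2+\kappa=1/\sn^2(R)$ on $\Gamma$. By part (ii) of that lemma, we may take $f=1$ in Theorem \ref{thm:sobolev}. Hence
$$
\frac{\vol(\Gamma)}{\sn^2(R)}\geq\Big(\frac{s_m}2\Big)^{2/m}\vol(\Gamma)^{(m-2)/m}.
$$
By \eqref{eq:model}, this says that $\per_C(E)=\vol(\Gamma)\geq\I(v)$, which contradicts $J_\varphi(E)<0$.

Now let $C$ be an arbitrary nonempty closed convex set. Let $B$ be a closed geodesic ball which meets $C$ and contains the closure of $\Omega$ in its interior. The distance from $C\cap B$ is a convex function. By the smoothing method of Greene and Wu \cite{greene-wu} (see \cite[Sec. 4]{ghomi-spruck}), we may approximate it within $\e/4$ by a smooth convex function $F$ on a larger ball. Then, for small $\e$, the set $C_\e:=\{F\leq\e/2\}$ is compact and convex, has smooth boundary, contains $C\cap B$, and lies within distance $\e$ of $C$. So the first case gives
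$$
\per_C(\Omega)\geq\per_{C_\e}(\Omega\setminus C_\e)\geq\I\big(\vol(\Omega\setminus C_\e)\big).
$$
Letting $\e\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of the equality case in Theorem \ref{thm:main}]
Suppose that $C$ has smooth boundary, and equality holds in \eqref{eq:RII} with $v:=\vol(\Omega)>0$. By the inequality just proved, $\Omega$ minimizes $J_\varphi$ for $\varphi\equiv1$. Let $\Gamma$ be as in Lemma \ref{lem:regular}. Then
$$
|\HH|^2+\kappa\equiv\frac1{\sn^2(R)},\qquad\vol(\wh\Gamma)=s_m\sn^m(R).
$$
So the constant function $u:=\sn(R)^{-(m-2)/2}$ belongs to $H^1_0(\wh\Gamma)$, satisfies the equation in \eqref{eq:extremal}, and has $V=s_m$. By \eqref{eq:sobolev-double}, $u$ is extremal. Thus $\mathcal{D}=2$ by Proposition \ref{prop:volume}.

Since $w=1/\sn(R)$ is constant, Lemma \ref{lem:lower} shows that $\rho_b\equiv\ol\rho$ on $\wh\Gamma$, and $\ol\rho(1-\kappa\ol\rho/4)=\sn^2(R)$. By \eqref{eq:Psi} it follows that $\ol\rho=\Psi(R)$. Furthermore, $\nu$ is invariant under the involution of $\wh M$. As the barycenter is unique, $b\in C$. We conclude that $\Gamma$ lies on the geodesic sphere $\partial B_R(b)$ of $M$.

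Let $\Theta$ be the set of unit vectors $\theta\in T_bM$ such that $\exp_b(R\theta)$ is an interior point of $\Gamma$. This is an open subset of the unit sphere. Set
$$
\Omega':=\{\exp_b(r\theta)\mid\theta\in\Theta,\;0<r<R\}.
$$
By Hessian comparison, all principal curvatures of $\partial B_R(b)$ are at least $h$. Along $\Gamma$ their mean is $h$, so there they are all equal to $h$. By the equality case of Riccati comparison, the shape operators of the spheres centered at $b$ then agree with those of the model space along each segment $\exp_b(r\theta)$, $\theta\in\Theta$, $r\leq R$. Hence the metric of $\Omega'$ in polar coordinates is $dr^2+\sn^2(r)\,d\theta^2$. In particular $\vol(\Gamma)=\vol(\Theta)\sn^m(R)$. So
$$
\vol(\Theta)=\frac{s_m}2,\qquad\vol(\Omega')=v.
$$

Next we show that $\Omega=\Omega'$ up to a null set. The reduced boundary of $\Omega$ in $M\setminus C$ lies on $\partial B_R(b)$. So we may assume that $\Omega$ is a union of components of $(M\setminus C)\setminus\partial B_R(b)$. Since $C$ is convex and contains $b$, a ray from $b$ which has left $C$ never returns to it. Thus the components outside $B_R(b)$ are unbounded, and $\Omega\subset B_R(b)$. For the same reason, the ray from $b$ through a point $x\in\Omega$ stays in $\Omega$ beyond $x$, until it meets $\partial B_R(b)$ at a point outside $C$. Near that point $\Omega$ coincides with $B_R(b)$, so the point belongs to $\Gamma$. Therefore $\Omega\subset\Omega'$. Since the two sets have the same volume, they agree up to a null set.

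It follows that the open set $\Omega'$ is disjoint from the interior of $C$. So $b\in\partial C$, and $\Theta$ lies in the hemisphere $\langle\theta,N(b)\rangle\geq0$. As $\vol(\Theta)=s_m/2$, it fills this hemisphere up to a null set. Thus, up to a null set, $\Omega$ is the geodesic half-ball of radius $R$ centered at $b$. By continuity, the metric of this half-ball is $dr^2+\sn^2(r)\,d\theta^2$ everywhere, as claimed.
\end{proof}

\begin{note}\label{note:filling}
The main theorem of \cite{openai2} states that every compactly supported integral cycle of dimension at least $2$ in a proper CAT$(0)$ space bounds a compactly supported integral current which obeys the sharp Euclidean mass bound. For $\kappa=0$ this gives another route to \eqref{eq:RII}. Let $T$ be the difference of the two copies of $\Omega$ in $\wh M$. Then $T$ has mass $2\vol(\Omega)$, and $\partial T$ has mass $2\per_C(\Omega)$, since the parts of the boundary on $C$ cancel. As $\wh M$ is contractible and $n$-dimensional, $T$ is the only compactly supported filling of $\partial T$, and so it obeys the bound. This argument gives neither the hyperbolic comparison nor the case of equality.
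\end{note}

\end{document}
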